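# Kinetically constrained models out of equilibrium at all densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cancrini, Martinelli, Schonmann and Toninelli proved that the one-dimensional East model converges exponentially fast to equilibrium from any Bernoulli measure with vacancies. We prove the same statement, throughout the open ergodic regime, for every oriented kinetically constrained model on $\mathbb Z^d$ and for every model with a closed hemisphere of unstable directions. This covers the North-East model, the FA-1f model in every dimension, and all ergodic one-dimensional models. For FA-1f a single initial vacancy suffices, which proves two conjectures of Martinelli, Shapira and Toninelli. We also prove linear mixing time for the second class, and convergence after a small quench for general models, including FA-2f. The main tool is a hypercontractive estimate whose exponent varies slowly in space.

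## 1. Introduction

### 1.1 Models

A configuration is $\eta\in\{0,1\}^{\mathbb Z^d}$. A site $x$ is *empty* if $\eta_x=0$ and *filled* otherwise. An *update family* $\mathcal U$ is a finite nonempty collection of finite nonempty subsets of $\mathbb Z^d\setminus\{0\}$, called rules. Put $c_x(\eta)=1$ if $x+U$ is entirely empty for some $U\in\mathcal U$, and $c_x(\eta)=0$ otherwise.

Fix $q\in(0,1)$ and let $p=1-q$. In the kinetically constrained model (KCM), each site has a rate-one Poisson clock. Each ring carries an independent coin, equal to $0$ with probability $q$. A ring at $x$ is *legal* if $c_x=1$, and then $\eta_x$ takes the value of the coin. We write $\eta(t)$ for the process and $P_t$ for its semigroup. The product measure $\mu=\mu_q$ with vacancy density $q$ is reversible.

*Bootstrap percolation* empties, at each step, all sites with $c_x=1$. Let $\tau$ be the first step at which the origin is empty, and set
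$$q_c=\inf\{q:\mu_q(\tau<\infty)=1\},\qquad \tilde q_c=\inf\{q:\mu_q(\tau>n)\text{ decays exponentially in }n\}.$$
The number $q_c$ is the ergodicity threshold of the KCM [8].

A unit vector $u$ is *unstable* if some rule lies in $\{y:\langle y,u\rangle<0\}$. We consider two classes of families.

* $\mathcal U$ is **oriented** if all its rules lie in one such half-space. An example is the North-East model $\{\{e_1,e_2\}\}$.
* $\mathcal U$ is **strictly supercritical** if some closed hemisphere consists of unstable directions. (The usual term *supercritical* asks for an open hemisphere.) These families have $q_c=0$.

The FA-$j$f model requires $j$ empty nearest neighbours. Both FA-1f and the East model $\{\{e_1\},\dots,\{e_d\}\}$ are strictly supercritical in every dimension. For $d=1$, every family with an unstable direction is strictly supercritical. The remaining one-dimensional families are not ergodic, because long filled intervals never change.

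### 1.2 Previous results

The basic question is whether the process started from $\mu_{q_0}$ converges to $\mu_q$ whenever $q,q_0>q_c$.

Cancrini, Martinelli, Schonmann and Toninelli [2] proved exponential convergence for the one-dimensional East model for all $q,q_0>0$. They also treated one-dimensional models started near equilibrium. They noted that their method applies neither to FA-$j$f nor to the North-East model. The best later results are as follows.

* **East model, $d\ge2$.** For all densities, Chleboun, Faggionato and Martinelli [4] proved stretched exponential convergence and linear mixing time. Marêché [12] proved exponential convergence.
* **FA-1f.** Blondel, Cancrini, Martinelli, Roberto and Toninelli [1] proved convergence for $q>1/2$, with an exponential rate when $d=1$. Mountford and Valle [17] obtained the exponential rate in all dimensions for $q$ near $1$. The statements for all $q$ on $\mathbb Z$ are Conjectures 1 and 2 of Martinelli, Shapira and Toninelli [15], who treat several variants of the model. Conjecture 1 is still listed as open in [5].
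* **General families.** For $q$ near $1$, Marêché [13] treated supercritical families. Hartarsky and F. Toninelli [9] then proved exponential convergence for all families and all $q_0>\tilde q_c$, as well as linear mixing time, again for $q$ near $1$.
* **Oriented families.** For all $q>q_c$, Chleboun [3] proved linear mixing time in boxes. Lin and Smith [11] proved cutoff and a shape theorem for the North-East model. These theorems assume an exterior that is empty or in equilibrium, and do not concern a quench on all of $\mathbb Z^d$.

### 1.3 New results

Let $\|\nu-\nu'\|_A$ be the supremum of $|\nu(G)-\nu'(G)|$ over events $G$ depending only on the sites of $A$.

**Theorem 1.** *Assume one of the following.*

*(a) $\mathcal U$ is strictly supercritical, $q\in(0,1)$ and $q_0\in(0,1]$.*

*(b) $\mathcal U$ is oriented, $q\in(q_c,1)$ and $q_0\in(q_c,1]$.*

*Then there are $c,C>0$ such that, for all $t\ge0$,*
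$$\int\|\delta_\eta P_t-\mu\|_{[-ct,ct]^d}\,\mu_{q_0}(d\eta)\le Ce^{-ct}.\tag{1.1}$$

In particular, $\int|P_tf-\mu(f)|\,d\mu_{q_0}\le C_fe^{-ct}$ for every local function $f$. This is the estimate proved in [2] for the East model. It fails if $q_0<q_c$, since the origin then stays filled forever with positive probability.

**Theorem 2.** *For FA-1f on $\mathbb Z^d$, with any $d\ge1$ and any $q\in(0,1)$, there are $c,C>0$ such that*
$$\|\delta_\eta P_t-\mu\|_{[-ct,ct]^d}\le Ce^{-ct}$$
*whenever $\eta$ has an empty site in $[-ct,ct]^d$.*

Hence $\nu P_t\to\mu$ for every law $\nu$ under which a vacancy exists almost surely. The convergence is exponential if $\nu([-n,n]^d\text{ is filled})$ decays exponentially in $n$. For $d=1$ these two statements are Conjectures 1 and 2 of [15].

For finite $\Lambda$, let $P_t^\Lambda$ be the semigroup in $\Lambda$ with all outside sites kept empty.

**Theorem 3.** *Let $\mathcal U$ be strictly supercritical and $q\in(0,1)$. There are $c,C>0$ such that, for every finite $\Lambda$ and every $t\ge C|\Lambda|^{1/d}$,*
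$$\max_\eta\|\delta_\eta P_t^\Lambda-\mu\|_\Lambda\le Ce^{-ct}.$$

Together with the known lower bound [8, Proposition 3.12], this gives mixing time $\Theta(n)$ in a box of side $n$.

**Theorem 4.** *Let $\mathcal U$ be any family with an unstable direction, and let $q\in(\tilde q_c,1)$. There are $c,C>0$ such that, if $|q_0-q|\le c$ and $t\ge2$, the left side of (1.1) is at most*
$$C\exp\big(-ct/(\log t)^{2d(d+1)}\big).$$

For FA-$j$f with $j\le d$ one has $\tilde q_c=0$ [18], so Theorem 4 applies at every $q$. We do not settle large quenches outside the two classes of Theorem 1, for instance for FA-2f.

### 1.4 Method

The spectral gap alone does not suffice, because the light cone of the origin contains entropy of order $t^d$. We show that the relevant entropy can be localised. By reversibility, the entropy entering a box of side $R$ in time $R^{5/4}$ is $o(R^d)$, whatever the outside configuration is. On the other hand, a box rich in vacancies relaxes a larger nearby box in time $O(R)$. The gap between these time scales lets equilibrium spread from scale $R$ to scale $2R$.

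Section 3 combines Gross's proof of hypercontractivity [6] with the idea of Holley and Stroock [10] of bounding entropy flux by entropy production. Logarithmic Sobolev inequalities restricted to a good set were used for KCM in [1]. Step 2 of Lemma 14 is an argument of Martinelli and Toninelli [16].

Besides textbook facts, the proofs use two published results.

**Fact A** (generalised East chain [14, Proposition 3.4]). *Let $(X,\pi)$ be a finite probability space and let $G\subset X$ have $\pi(G)>0$. There is $C$ such that, for all $n$ and all $f:X^n\to\mathbb R$,*
$$\operatorname{Var}(f)\le C\sum_{j=1}^n\pi^{\otimes n}\big(1_{\{\omega_{j-1}\in G\}}\operatorname{Var}_jf\big),$$
*where the indicator is $1$ for $j=1$.*

**Fact B** (Hartarsky [7]). *If $\mathcal U$ is oriented, then $\tilde q_c=q_c$.*

## 2. Preliminaries

Constants $c,C>0$ may change from line to line. They never depend on lengths, times or configurations. Theorems 1–4 need only be proved for large $t$.

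**Cells.** We use a partition of $\mathbb Z^d$ into finite cells $\Gamma_z$, $z\in\mathbb Z^d$, specified in Sections 4 and 7. Each $\Gamma_z$ is the translate of $\Gamma_0$ by a vector depending linearly on $z$. Constraints in $\Gamma_z$ involve only the cells $\Gamma_y$ with $|y-z|_\infty\le1$.

We identify a set of indices with the union of its cells. We write $\#A$ for its number of cells and $|A|$ for its number of sites. Let
$$Q_n(a)=\{z:|z-a|_\infty\le n\},\qquad Q_n=Q_n(0),\qquad \mathbf 1=(1,\dots,1).$$
For large $n$, the cube $Q_n$ contains all sites of $[-cn,cn]^d$.

**Variance and entropy.** The operators $\mu_A$, $\operatorname{Var}_A$ and $\operatorname{Ent}_A$ act on the variables in $A$, where $\operatorname{Ent}_Ag=\mu_A(g\log g)-\mu_A(g)\log\mu_A(g)$. The generator is
$$\mathcal Lf(\eta)=\sum_xk_x(\eta)\big(f(\eta^x)-f(\eta)\big),\qquad k_x=c_x\,\big(q\eta_x+p(1-\eta_x)\big),$$
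where $\eta^x$ is $\eta$ flipped at $x$. Put $D_x(f)=\mu(c_x\operatorname{Var}_xf)$ and $D_A=\sum_{x\in A}D_x$. We write $D$ for the sum over all sites.

We use subadditivity of variance and entropy for product measures, and the inequality $\mu_A(\operatorname{Var}_Bf)\le\operatorname{Var}_Af$ for $B\subset A$. Together with the two-point logarithmic Sobolev inequality, these give
$$\operatorname{Ent}_Ag\le C|A|\operatorname{Var}_A\sqrt g\le C|A|\,\mu_A(g).\tag{2.1}$$
For a probability measure $\rho=g\mu$, let $H_A(\rho)$ be the entropy of its marginal on $A$ relative to $\mu$. It increases with $A$. By convexity,
$$H_A(\rho)\le\mu(\operatorname{Ent}_Ag)\le C|A|.\tag{2.2}$$

**Truncation.** Let $\nu$ be a measure in finite volume with mass $|\nu|\le1$. Suppose $\nu(G)\le e^a\mu(G)^\beta$ for all events $G$. Removing the set $\{d\nu/d\mu>e^m\}$ shows that
$$\nu\le e^m\mu\quad\text{after discarding mass at most }e^{a-\beta m}.\tag{2.3}$$

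**Spectral gap.** Suppose $\gamma\operatorname{Var}f\le D(f)$ for all local $f$. Empty boundary conditions only increase the constraints $c_x$, so $P^\Lambda_t$ has spectral gap at least $\gamma$. Therefore
$$|\nu|\le1,\quad\nu\le e^m\mu\quad\Longrightarrow\quad\big\|\nu P^\Lambda_t-|\nu|\mu\big\|_\Lambda\le e^{m/2-\gamma t}.\tag{2.4}$$

**Finite speed.** There is an integer $v\ge1$ with the following property. For $s\ge vt$, there is an exceptional event of probability at most $C|Q_n|e^{-s}$, determined by the clocks in $Q_{n+s}$. Off this event, the trajectory in $Q_n$ during $[0,t]$ is determined by the initial state, clocks and coins in $Q_{n+s}$. This holds for any boundary conditions, including periodic or time-dependent ones.

Indeed, influence from outside requires a chronological chain of at least $s$ rings in equal or adjacent cells. The expected number of chains of $j$ rings ending in $Q_n$ is at most $|Q_n|(Ct)^j/j!$.

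## 3. Local hypercontractivity

In this section $\Lambda$ is finite, and each $c_x:\{0,1\}^\Lambda\to\{0,1\}$ is any function that does not depend on $\eta_x$. For $V\ge0$ define the killed semigroup
$$P_t^VF(\eta)=\mathbb E_\eta\Big[e^{-\int_0^tV(\eta(s))ds}F(\eta(t))\Big].$$
The mass lost by killing is at most $\int_0^t\mathbb E\,V(\eta(s))\,ds$.

Fix sets $\emptyset=A_{-1}\subset A_0\subset A_1\subset\cdots$ with $A_j=\Lambda$ for large $j$. Assume that $c_x$ depends only on $A_{j+1}$ whenever $x\in A_j$. For a probability measure $\rho$, let $g_j$ be the density of its marginal on $A_j$ with respect to $\mu$, and let $H_j=H_{A_j}(\rho)$.

For $\lambda>0$, a *$\lambda$-weight* is a nonnegative sequence $\theta=(\theta_j)_{j\ge0}$ such that
$$0<|\theta|:=\sum_j\theta_j\le\tfrac14,\qquad \theta_j\le\lambda\sum_{i>j}\theta_i\quad\text{for all }j.$$
Such a sequence has infinitely many positive terms. The second condition holds for all nonnegative combinations of the probability vectors
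$$\vartheta^n_j=\lambda(1+\lambda)^{-(j-n+1)}1_{\{j\ge n\}}.$$

The next lemma is the key estimate. Its error term is quadratic in $\lambda$.

**Lemma 5.** *Let $\theta$ be a $\lambda$-weight, let $\rho$ be strictly positive, and put $\Psi=\prod_jg_j^{\theta_j}$. Then*
$$\rho\Big(\frac{\mathcal L\Psi}{\Psi}\Big)\le-\sum_j\theta_jD_{A_{j-1}}(\sqrt{g_j})+6\lambda^2\sum_j\theta_j|A_j|.$$

*Proof.* Fix $x\in A_n\setminus A_{n-1}$. Put $r_j=g_j(\eta^x)/g_j(\eta)$, $w=\sum_{j>n}\theta_j$ and $\beta=2\theta_n\le\frac12$. We have $r_j=1$ for $j<n$. The arithmetic-geometric mean inequality, with weights $\frac12$, $(2\theta_j)_{j>n}$ and $\frac12-2w$, gives
$$\frac{\Psi(\eta^x)}{\Psi(\eta)}-1\le\frac12(r_n^\beta-1)+2\sum_{j>n}\theta_j(\sqrt{r_j}-1).\tag{3.1}$$
For $j>n$, the rate $k_x$ depends only on $A_j$. Reversibility then gives
$$\rho\big(k_x(\sqrt{r_j}-1)\big)=-D_x(\sqrt{g_j}).\tag{3.2}$$

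It remains to bound $X=\rho(k_x(r_n^\beta-1))$. Write $\rho=g\mu$, and let $\omega$ be the configuration on $A_n\setminus\{x\}$. For $i=0,1$ set
$$h_i=\mu(g\mid\omega,\eta_x=i),\qquad a_i=\mu(c_xg\mid\omega,\eta_x=i)\le h_i.$$
Then $X=pq\,\mu(Y)$, where
$$Y=a_1\big((h_0/h_1)^\beta-1\big)+a_0\big((h_1/h_0)^\beta-1\big).$$
For $j>n$, we may replace $g$ by $g_j$ in the definition of $a_i$. Since $c_x$ does not depend on $\eta_x$, the triangle inequality in $L^2$, conditionally on $\omega$, gives
$$pq\,\mu\big((\sqrt{a_1}-\sqrt{a_0})^2\big)\le D_x(\sqrt{g_j})\qquad(j>n).\tag{3.3}$$

We claim that, for $0<\kappa\le1$,
$$Y\le\kappa(\sqrt{a_1}-\sqrt{a_0})^2+6\beta^2(h_0+h_1)/\kappa.\tag{3.4}$$
By symmetry we may assume $y=h_0/h_1\ge1$. Put $s=1-y^{-\beta}$, so that $0\le s\le\beta\log y$. Then
$$Y=s(a_1-a_0)+a_1s^2y^\beta,$$
and
$$s(a_1-a_0)\le2s\sqrt{a_1}\,(\sqrt{a_1}-\sqrt{a_0})\le\kappa(\sqrt{a_1}-\sqrt{a_0})^2+a_1s^2/\kappa.$$
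Since $a_1\le h_0/y$, we also have
$$a_1s^2\le a_1s^2y^\beta\le\beta^2h_0\,y^{-1/2}\log^2y\le3\beta^2h_0.$$
This proves (3.4).

Take $\kappa=2w$. Using (3.3), the bound $pq\,\mu(h_0+h_1)\le1$, and $\theta_n\le\lambda w$, we get
$$\tfrac12X\le\sum_{j>n}\theta_jD_x(\sqrt{g_j})+6\lambda^2w.$$
By (3.1) and (3.2), the site $x$ contributes at most $\sum_{j>n}\theta_j\big(6\lambda^2-D_x(\sqrt{g_j})\big)$ to $\rho(\mathcal L\Psi/\Psi)$. Summing over $x$ proves the lemma. ∎

For $F>0$ define
$$\Phi_\theta(F)=\max_\rho\Big\{\rho(\log F)-\sum_j\theta_jH_j\Big\},$$
where $\rho$ ranges over probability measures on $\{0,1\}^\Lambda$. If $A_0=\Lambda$, the Gibbs variational principle gives $\Phi_\theta(F)=\log\|F\|_{1/|\theta|}$, with norms taken under $\mu$.

**Proposition 6.** *Let $\theta(t)$, $0\le t\le T$, be $\lambda$-weights that are combinations of finitely many $\vartheta^n$ with $C^1$ coefficients. Let $V\ge0$, and let $b$ be continuous. Suppose that, for all $t$ and all strictly positive $\rho$,*
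$$\sum_j\dot\theta_j(t)H_j\le\sum_j\theta_j(t)D_{A_{j-1}}(\sqrt{g_j})+\rho(V)+b(t).\tag{3.5}$$
*Then, for all $F>0$,*
$$\Phi_{\theta(0)}(P_T^VF)\le\Phi_{\theta(T)}(F)+\int_0^T\Big(b(t)+6\lambda^2\sum_j\theta_j(t)|A_j|\Big)dt.$$

*Proof.* Put $F_t=P^V_{T-t}F$ and $\phi(t)=\Phi_{\theta(t)}(F_t)$. The function $\phi$ is Lipschitz, being a supremum of uniformly Lipschitz functions. Fix a point $t$ of differentiability and a maximiser $\rho$ at $t$.

The measure $\rho$ is strictly positive. Otherwise, replace it by $(1-\epsilon)\rho+\epsilon\mu$ with $\epsilon$ small. This changes $\rho(\log F_t)$ by $O(\epsilon)$ and increases no $H_j$. It decreases $H_j$ by at least $c\epsilon\log(1/\epsilon)$ whenever $A_j=\Lambda$, contradicting maximality.

The first-order condition now says that $F_t$ is a constant multiple of $\Psi=\prod_jg_j^{\theta_j(t)}$. The function $s\mapsto\rho(\log F_s)-\sum_j\theta_j(s)H_j$ lies below $\phi$ and touches it at $t$. Hence
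$$\phi'(t)=\rho(V)-\rho(\mathcal L\Psi/\Psi)-\sum_j\dot\theta_jH_j\ge-b(t)-6\lambda^2\sum_j\theta_j|A_j|,$$
by Lemma 5 and (3.5). Integrate over $[0,T]$. ∎

A special case is Gross's theorem with killing.

**Corollary 7.** *Let $L\ge1$, $m\ge0$ and $V\ge0$. Suppose that every probability density $g$ satisfies*
$$\operatorname{Ent}_\Lambda g\le L\,D(\sqrt g)+\mu(gV)+m.$$
*Then, for $0<w<\frac14$, $T=L\log\frac1{4w}$ and $F\ge0$, we have $\|P_T^VF\|_{1/w}\le e^m\|F\|_4$.*

*Proof.* Apply Proposition 6 with $A_0=\Lambda$, $\theta(t)=we^{t/L}\vartheta^1$ and $b(t)=m|\theta(t)|/L$. Then let $\lambda\downarrow0$. The case $F\ge0$ follows from $F>0$ by continuity. ∎

## 4. Functional inequalities and mixing time

In Sections 4–6, $\mathcal U$ is strictly supercritical. Let $\chi_z$ be the indicator that the cell $z$ is entirely empty.

**Lemma 8.** *The cells and an integer $r$ can be chosen so that, for all $z$, all $1\le i\le d$ and all local $f$,*
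$$\mu(\chi_{z-e_i}\operatorname{Var}_zf)\le C\,D_{Q_r(z)}(f).\tag{4.1}$$

For FA-1f this is immediate with single sites as cells, and we make that choice.

*Proof.* Let $u_0$ be the centre of the unstable closed hemisphere. By compactness there is $\alpha\in(0,1)$ with the following property. For every unit vector $u$ with $\langle u,u_0\rangle\ge-\alpha$, some rule $U$ satisfies $\langle y,u\rangle\le-\alpha$ for all $y\in U$. Let $\mathcal C$ be the open convex cone generated by the unit vectors $e$ with $|e-u_0|<\alpha$. Choose $\kappa$ so that $2\kappa\alpha>|y|^2$ for every element $y$ of every rule.

Suppose that all lattice points of the closed ball $B(o,\kappa)$ are empty. We show that bootstrap percolation empties all lattice points of $o+\mathcal C$. Slide the ball along $o+se$, $s\ge0$, with $e$ as above. When a lattice point $x$ first enters the ball, we have $x=o+se+\kappa u$ for a unit vector $u$ with $\langle u,e\rangle\ge0$. Thus $\langle u,u_0\rangle\ge-\alpha$. The corresponding rule $U$ satisfies $|\kappa u+y|<\kappa$ for all $y\in U$. So every point of $x+U$ entered the ball strictly earlier, and induction empties $x$.

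Choose linearly independent $b_1,\dots,b_d\in\mathcal C\cap\mathbb Z^d$, and put $\Pi=\sum_i[0,1)b_i$. The closure of each $\Pi+b_i$ is a compact subset of $\mathcal C$. Hence some interior point $o$ of $\Pi$, close to $0$, satisfies $\Pi+b_i\subset o+\mathcal C$ for all $i$. For a large integer $\ell$ set
$$\Gamma_z=\mathbb Z^d\cap\ell\Big(\Pi+\sum_iz_ib_i\Big).$$
These cells meet the requirements of Section 2, and $\ell\Pi\supset B(\ell o,\kappa)$. Thus bootstrap percolation started from $\Gamma_{z-e_i}$ empties $\Gamma_z$.

Consequently there is a bounded set $Z\supset\Gamma_z$, disjoint from $\Gamma_{z-e_i}$, with the following property. Whenever $\chi_{z-e_i}=1$, the set $Z$ can be emptied by legal flips inside $Z$. The chain in $Z$ is then irreducible. There are finitely many relevant boundary conditions, so on this event
$$\mu_Z(\operatorname{Var}_zf)\le\operatorname{Var}_Zf\le C\sum_{x\in Z}\mu_Z(c_x\operatorname{Var}_xf).$$
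Averaging gives (4.1). ∎

Let $z_0,\dots,z_n$ be a path of cells with steps in $\{e_1,\dots,e_d\}$. Fact A and (4.1) give
$$\mu\big(\chi_{z_0}\operatorname{Var}_{\{z_1,\dots,z_n\}}f\big)\le C\sum_{j=1}^nD_{Q_r(z_j)}(f).\tag{4.2}$$

This implies a spectral gap. Split a cube containing the support of $f$ into parallel rows. Apply (4.2) to each row, with $z_0$ just outside the cube, so that $\chi_{z_0}$ averages to $q_*:=\mu(\chi_0)>0$. Subadditivity gives $\gamma\operatorname{Var}f\le D(f)$ for some $\gamma>0$. So (2.4) is available.

Call a cube **active** if a fraction at least $q_*/2$ of its cells are empty. By Hoeffding's inequality, there is $c_*>0$ with
$$\mu(Q_R\text{ is inactive})\le e^{-c_*R^d}.\tag{4.3}$$
For cubes $S$ and $B$, write $S\prec B$ if $z_i<y_i$ for all $z\in S$, all $y\in B$ and all $i$.

**Lemma 9.** *Let $R\ge1$ be an integer. Let $S=Q_R(a)$ and $B$ be cubes inside $Q_{21R}(b)$ with $S\prec B$. Then every local $g\ge0$ satisfies*
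$$\mu(\operatorname{Ent}_Bg)\le CR\,D_{Q_{21R+r}(b)}(\sqrt g)+CR^d\,\mu\big(g\,1_{\{S\text{ inactive}\}}\big).$$

*Proof.* Whether $S$ is active does not depend on the variables in $B$. On the event that $S$ is inactive, (2.1) gives the last term.

Split $B$ into rows $I$ parallel to $e_d$. By subadditivity and (2.1),
$$\mu\big(1_{\{S\text{ active}\}}\operatorname{Ent}_Bg\big)\le\frac{CR}{\#S}\sum_{z\in S}\sum_I\mu\big(\chi_z\operatorname{Var}_I\sqrt g\big).$$
Let $y_1,\dots,y_{d-1}$ be the constant coordinates of $I$. Starting from $z$, increase the first coordinate to $y_1$, then the second to $y_2$, and so on. Finally, increase the last coordinate until the end of $I$. This path contains $I$, so (4.2) bounds the term indexed by $(z,I)$.

Requiring a given cell to lie on the $i$-th leg of the path fixes $y_1,\dots,y_{i-1}$ and $z_{i+1},\dots,z_d$. This leaves $d$ free coordinates of the pair $(z,I)$. So each cell is used by at most $CR^d$ paths. Since $\#S\ge R^d$, the lemma follows. ∎

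**Proposition 10.** *There is $C_1$ with the following property. Let $\Lambda$ be finite, and let $\nu\le e^m\mu$ be a measure on $\{0,1\}^\Lambda$ with $|\nu|\le1$ and $m\ge0$. If $t\ge C_1m^{1/d}$, then*
$$\big\|\nu P_t^\Lambda-|\nu|\mu\big\|_\Lambda\le C|\Lambda|e^{-ct}.$$

*Proof.* We first show how to halve $m$ when $m\ge1$. Let $R=\lceil(3m/c_*)^{1/d}\rceil$. Tile space by translates $B$ of $Q_R$, and put $S_B=B-(2R+1)\mathbf 1$. At most $|\Lambda|$ tiles meet $\Lambda$. Summing Lemma 9 over these tiles gives, for densities $g$ on $\{0,1\}^\Lambda$,
$$\operatorname{Ent}_\Lambda g\le CR\,D(\sqrt g)+\mu(gV),\qquad V=CR^d\sum_B\mu(S_B\text{ inactive}\mid\eta_\Lambda).$$
The inequality remains true for the larger Dirichlet form with empty boundary conditions. By (4.3), $\mu(V)\le CR^d|\Lambda|e^{-3m}$.

Apply Corollary 7 with $w=1/16$ and no additive constant. It gives a time $T\le Cm^{1/d}$ such that, for every event $G$,
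$$\nu P_T^V(G)\le e^{m/16}\|P_T^V1_G\|_{16}\le e^{m/16}\mu(G)^{1/4}.$$
Since $\nu P_s^\Lambda\le e^m\mu$ for all $s$, the killed mass is at most $Te^m\mu(V)\le C|\Lambda|e^{-m}$. By (2.3), we get $\nu P_T^\Lambda\le e^{m/2}\mu$ after discarding mass at most $C|\Lambda|e^{-m/16}$.

We may assume $\gamma t\ge2$. Repeat the halving step as long as the current exponent exceeds $\gamma t/2$. The total time is at most $C\sum_{i\ge0}(2^{-i}m)^{1/d}$, which is at most $t/2$ if $C_1$ is large. The total discarded mass is at most $C|\Lambda|e^{-\gamma t/32}$. During the remaining time, (2.4) gives an error of at most $e^{-\gamma t/4}$. ∎

**Proof of Theorem 3.** Apply Proposition 10 to $\delta_\eta\le e^{C|\Lambda|}\mu$. The factor $|\Lambda|\le Ct^d$ is absorbed by decreasing $c$. ∎

## 5. Active cubes spread

For an integer $K\ge1$, to be chosen below, define
$$E(a,R,s)=\{Q_R(a)\text{ is active at all times in }[s,s+KR]\}.$$

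**Proposition 11.** *For every $\varepsilon>0$ there is $K$ such that the following holds for all large integers $R$. Let $\eta$ be any configuration, let $a\in[-20R,-6R]^d$, and let $KR\le t\le R^{5/4}$. Then, for every event $G$ depending only on $Q_{2R}$,*
$$\mathbb P_\eta\big(E(a,R,0),\ \eta(t)\in G\big)\le e^{\varepsilon R^d}\mu(G)^{1/8}.$$

*Proof.* We work in $\Lambda=Q_n$ with empty boundary conditions and $n>22R$. All bounds are uniform in $n$, so finite speed allows us to let $n\to\infty$ at the end.

Take $A_j=Q_{\min(j,n)}$, $\lambda=R^{-2/3}$ and $T=KR$. For $\alpha\in(0,\frac18]$, use the $\lambda$-weights
$$\theta(s)=\frac{s}{8T}\,\vartheta^{2R}+\alpha\,\vartheta^{22R},\qquad0\le s\le T.$$
The geometric tails have length $R^{2/3}$. So, by (2.2), for large $R$,
$$\sum_j(\vartheta_j^{2R}+\vartheta_j^{22R})|A_j|\le CR^d,\qquad\sum_j\vartheta_j^{2R}H_j\le H_{4R}+1.\tag{5.1}$$

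Let $S=Q_R(a)$, so that $S\prec Q_{4R}$. For each $j\ge22R$, apply (2.2) and Lemma 9 to $g_j$:
$$H_{4R}\le CR\,D_{A_{j-1}}(\sqrt{g_j})+\rho(V),\qquad V=CR^d1_{\{S\text{ inactive}\}}.$$
Averaging over $j$ with weights $\vartheta^{22R}$, and using (5.1), we obtain
$$\sum_j\dot\theta_jH_j\le\frac CK\sum_j\vartheta_j^{22R}D_{A_{j-1}}(\sqrt{g_j})+\rho(V)+\frac1T.$$
Here $C$ does not depend on $K$ or $\alpha$. Thus (3.5) holds with $b=1/T$ once $K\ge C/\alpha$.

On $[T,t]$ keep the weight equal to $\theta(T)$. There (3.5) holds with $V=0$ and $b=0$. Applying Proposition 6 on both intervals gives
$$\Phi_{\theta(0)}(P_T^VP_{t-T}F)\le\Phi_{\theta(T)}(F)+1+C\lambda^2R^dt\le\Phi_{\theta(T)}(F)+CR^{d-1/12}.$$

Let $F>0$ depend only on $Q_{2R}$. Since $\sum_j\theta_j(T)H_j\ge\frac18H_{2R}$, we have $\Phi_{\theta(T)}(F)\le\log\|F\|_8$. Testing $\Phi_{\theta(0)}$ with $\rho=\delta_\eta$ now yields
$$\log P_T^VP_{t-T}F(\eta)\le\log\|F\|_8+C\alpha R^d+CR^{d-1/12}.$$
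Choose $\alpha$ so that $C\alpha\le\varepsilon/2$, then choose $K$, and then take $R$ large. No killing occurs on $E(a,R,0)$. Letting $F\downarrow1_G$ finishes the proof. ∎

From now on fix $\varepsilon>0$ with
$$\varepsilon\le c_*/8,\qquad C_1(16\varepsilon)^{1/d}\le1/v,\tag{5.2}$$
and fix the corresponding $K$.

**Lemma 12.** *For large $R$ and all $\eta$, $a$ and $s$,*
$$\mathbb P_\eta\big(E(a,R,s)\setminus E(a+8R\mathbf 1,2R,s+KR)\big)\le e^{-cR}.$$
*Moreover, $\mathbb P_\mu(E(0,R,0)^c)\le e^{-cR}$.*

*Proof.* By the Markov property and translation invariance, we may take $s=0$ and $a=-8R\mathbf 1$. Proposition 11, (4.3) and (5.2) give, for each $t\in[KR,3KR+1]$,
$$\mathbb P_\eta\big(E(a,R,0),\ Q_{2R}\text{ inactive at time }t\big)\le e^{-c_*R^d/8}.$$
Consider the first time in $[KR,3KR]$ at which $Q_{2R}$ is inactive, if there is one. With conditional probability $e^{-1}$, no clock in $Q_{2R}$ rings during the next $1/|Q_{2R}|$ units of time. Integrating the last display over $t$ therefore bounds the required probability by
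$$e\,|Q_{2R}|\,(2KR+1)\,e^{-c_*R^d/8}.$$
The second assertion follows in the same way from (4.3) and stationarity. ∎

**Lemma 13.** *Let $R$ be large and $8KR\le t\le16KR$. Let $\mathcal E$ be the union of the events $E(a,R,s)$ over cells $a\in[-20R,-6R]^d$ and integers $s\in[0,t/2]$. Then, for every $\eta$,*
$$\|\delta_\eta P_t-\mu\|_{Q_R}\le\mathbb P_\eta(\mathcal E^c)+e^{-cR}.$$

*Proof.* Put $t'=t-R/v$. Partition $\mathcal E$ into at most $CR^{d+1}$ events $E'$, each determined by time $t'$ and contained in a single $E(a,R,s)$. Fix one of them, and let $\nu$ be the marginal on $Q_{2R}$ of $\mathbb P_\eta(E',\ \eta(t')\in\cdot)$.

We have $KR\le t'-s\le R^{5/4}$. So the Markov property at time $s$ and Proposition 11 give $\nu(G)\le e^{\varepsilon R^d}\mu(G)^{1/8}$ for all $G$. By (2.3), $\nu\le e^{16\varepsilon R^d}\mu$ after discarding mass at most $e^{-\varepsilon R^d}$.

During $[t',t]$, replace the process by the chain in $Q_{2R}$ with empty boundary conditions. By finite speed, this changes the final state in $Q_R$ with probability at most $CR^de^{-R}$. By (5.2), Proposition 10 applies to this time interval. Hence
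$$\big\|\mathbb P_\eta(E',\ \eta(t)\in\cdot)-\mathbb P_\eta(E')\mu\big\|_{Q_R}\le CR^de^{-cR}.$$
Summing over $E'$ proves the lemma. ∎

## 6. Proofs of Theorems 1(a) and 2

### 6.1 Chains and seeds

Let $R_k=2^kR_0$, where $R_0$ is a large integer. The *chain* rooted at $(a,s)$ is the sequence of events
$$E_k(a,s)=E\big(a+8(R_k-R_0)\mathbf 1,\ R_k,\ s+K(R_k-R_0)\big),\qquad k\ge0.$$
Its *failure at level $k$* is the event $F_0=E_0^c$ for $k=0$, and $F_k=E_{k-1}\setminus E_k$ for $k\ge1$. The event $F_k(a,s)$ depends only on the trajectory in $Q_{9R_k}(a)$ during $[s,s+2KR_k]$.

Put $N=9+2Kv$. By the second part of Lemma 12, some configuration $\eta^*$ satisfies $\mathbb P_{\eta^*}(F_0(0,0))\le e^{-cR_0}$. Say that $\eta$ has a **seed** at $a$ if its restriction to $Q_{NR_0}(a)$ is the translate of the restriction of $\eta^*$ to $Q_{NR_0}$.

There is $c_1>0$, independent of large $R_0$, with the following property. If the initial configuration has a seed at $a$, then for every $k\ge0$,
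$$F_k(a,0)\subset\widetilde F_k(a),\qquad\mathbb P\big(\widetilde F_k(a)\big)\le e^{-2c_1R_k},\tag{6.1}$$
where $\widetilde F_k(a)$ depends only on the clocks and coins in $Q_{NR_k}(a)$.

To see this, let $\widetilde F_k(a)$ be the union of the failure event for the process in $Q_{NR_k}(a)$ with empty boundary conditions and the exceptional event of finite speed. The probability bound follows from Lemma 12 for $k\ge1$, and from the choice of $\eta^*$ for $k=0$.

Fix $R_0$ so large that
$$\sum_{k\ge0}e^{-c_1R_k}\le\min\Big\{\frac12,\frac{c_1}{18N}\Big\}.\tag{6.2}$$

### 6.2 Proof of Theorem 1(a)

Given a large $t$, choose $R=R_n$ with $8KR\le t<16KR$. Fix $\eta$, and let $\mathcal J$ be the set of integers $j\in[14R,15R]$ such that $\eta$ has a seed at $-j\mathbf 1$.

Each event $E_n(-j\mathbf 1,0)$ is contained in the event $\mathcal E$ of Lemma 13. So on $\mathcal E^c$, the chain rooted at $(-j\mathbf 1,0)$ fails at some level $k_j$, for every $j\in\mathcal J$.

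By the Vitali covering lemma, there is then $\mathcal J'\subset\mathcal J$ such that the intervals $[j-NR_{k_j},j+NR_{k_j}]$, $j\in\mathcal J'$, are disjoint and their triples cover $\mathcal J$. In particular,
$$\sum_{j\in\mathcal J'}R_{k_j}\ge\frac{|\mathcal J|}{9N}.$$
For each fixed choice of such a set $\mathcal J'$ and such levels, the events $\widetilde F_{k_j}(-j\mathbf 1)$, $j\in\mathcal J'$, are independent. A union bound with (6.1) and (6.2) gives
$$\mathbb P_\eta(\mathcal E^c)\le e^{-c_1|\mathcal J|/(9N)}\Big(1+\sum_ke^{-c_1R_k}\Big)^{|\mathcal J|}\le e^{-c_1|\mathcal J|/(18N)}.$$
By Lemma 13,
$$\|\delta_\eta P_t-\mu\|_{Q_R}\le e^{-c|\mathcal J|}+e^{-cR}.\tag{6.3}$$

Now start from $\mu_{q_0}$, and let $u$ be an unstable direction. Consider the following event in the cube $Q_{NR_0+1}(a)$:

* the cube is initially empty;
* during $[0,1]$, its only rings are one ring, with coin $1$, at each filled site of the seed pattern;
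* these rings occur in order of nonincreasing $\langle x,u\rangle$.

All these rings are legal, so they create a seed at $a$ at time $1$. The event has a fixed positive probability, and such events in disjoint cubes are independent. Thus $\eta(1)$ satisfies $|\mathcal J|\ge cR$, except with probability $e^{-cR}$.

Apply (6.3) to $\eta(1)$. By the Markov property and convexity of the norm,
$$\int\|\delta_\eta P_{t+1}-\mu\|_{Q_R}\,\mu_{q_0}(d\eta)\le Ce^{-cR}.$$
Since $R>t/(16K)$, this proves (1.1). ∎

### 6.3 Proof of Theorem 2

Here cells are single sites. FA-1f is invariant under $x\mapsto-x$. So Lemma 13 also holds with $[6R,20R]^d$ in place of $[-20R,-6R]^d$.

Follow a tagged vacancy $X(s)$. When its site is filled, some neighbour is empty, and we move the tag to such a neighbour by a fixed rule. The number of jumps up to time $s$ is dominated by a Poisson variable of mean $s$.

Suppose $a$ is empty. A prescribed finite sequence of rings first empties $Q_{NR_0+1}(a)$ and then creates a seed at $a$. So there is a seed at $a$ one unit of time later with probability at least some $\pi_0>0$, uniformly in the configuration.

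We now use a restart argument. Put $\sigma_1=0$. Given $\sigma_i<\infty$, let $a_i=X(\sigma_i)$ and define $\sigma_{i+1}$ as follows.

* If there is no seed at $a_i$ at time $\sigma_i+1$, put $\sigma_{i+1}=\sigma_i+1$.
* If there is a seed, and the chain rooted at $(a_i,\sigma_i+1)$ first fails at level $k$, put $\sigma_{i+1}=\sigma_i+1+2KR_k$.
* If there is a seed and this chain never fails, put $\sigma_{i+1}=\infty$.

These are integer-valued stopping times. By (6.1) and (6.2), conditionally on the past at a finite $\sigma_i$, the increment $Z=\sigma_{i+1}-\sigma_i$ satisfies
$$\mathbb P(Z=\infty)\ge\pi_0/2,\qquad\mathbb P(s<Z<\infty)\le Ce^{-cs}.$$
So, for some small $\beta>0$, the conditional expectation of $e^{\beta Z}1_{\{Z<\infty\}}$ is at most $1-\pi_0/4$. Hence there is almost surely a last finite $\sigma_i$. Call it $\sigma$. Then
$$\mathbb E e^{\beta\sigma}\le\sum_{i\ge0}(1-\pi_0/4)^i=4/\pi_0.$$

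Choose $R=R_n$ with $8KR\le t<16KR$, and suppose $X(0)\in Q_{R/2}$. Except with probability $Ce^{-cR}$, we have $\sigma\le R/8$ and $X$ stays in $Q_R$ until time $R/8$. The event $E_n(X(\sigma),\sigma+1)$ occurs by the definition of $\sigma$. For large $t$, its cube is then centred in $[6R,9R]^d$, and its starting time is at most $t/2$. The reflected Lemma 13 gives
$$\|\delta_\eta P_t-\mu\|_{Q_R}\le Ce^{-cR}.$$
Since $R>t/(16K)$, the theorem follows. ∎

## 7. Proofs of Theorems 1(b) and 4

Put $q'=\min(q,q_0)$ for Theorem 1(b), and $q'=q$ for Theorem 4. In both cases $q'\le q$, and $\mu_{q'}(\tau>n)$ decays exponentially. For Theorem 1(b) this is Fact B. Constants in this section depend only on $\mathcal U$, $q$ and $q'$.

The conditions defining an unstable direction and an orientation are open, so we may take the relevant direction rational. After a change of basis of $\mathbb Z^d$, some rule $U_0$ lies in $\{x_d<0\}$. In the oriented case all rules do.

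### 7.1 Blocked cells

Let $r_0$ be the largest sup-norm of an element of a rule, and put $J=2r_0+1$. Use the cells $\Gamma_z=\ell_0z+\{0,\dots,\ell_0-1\}^d$, with $\ell_0$ large. Set
$$\Delta_z=\{y:y_d=z_d-1,\ |y-z|_\infty\le J\}.$$
Let $\hat c_z$ be the indicator that bootstrap percolation, started from the vacancies in $\Delta_z$ alone, empties the cell $z$. Then
$$\mu_{q'}(1-\hat c_z)\to0\qquad(\ell_0\to\infty).\tag{7.1}$$

To see this, take a slab of $r_0$ consecutive heights in the middle of the layer $\Delta_z$, extending laterally to distance $2r_0\ell_0$ from $\Gamma_z$. Once the slab is empty, the rule $U_0$ empties $\Gamma_z$ height by height. With probability at least $1-C\ell_0^{d-1}e^{-c\ell_0}$, bootstrap percolation empties the whole slab within $\ell_0/(4r_0)$ steps. In that case only initial vacancies in $\Delta_z$ are needed. This proves (7.1).

Put $\varepsilon_0=1/(4\#\Delta_0+4)$. Call $z$ **bad** in $\eta$ if
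$$\mu_A(1-\hat c_z)(\eta)>\varepsilon_0\quad\text{for some set of cells }A\subset\Delta_z.$$
This event depends only on $\Delta_z$ and is preserved by filling sites. By Markov's inequality and $q'\le q$,
$$\mu_{q'}(z\text{ is bad})\le2^{\#\Delta_0}\varepsilon_0^{-1}\mu_{q'}(1-\hat c_z).$$
Badness has a range of dependence that is bounded uniformly in $\ell_0$. So, for every finite set $Z$ of cells,
$$\mu_{q'}(\text{all cells of }Z\text{ are bad})\le\zeta^{\#Z},\tag{7.2}$$
where $\zeta\to0$ as $\ell_0\to\infty$.

Join two cells if their sup-distance is at most $J$. At most $C^n$ connected sets of $n$ cells contain a given cell. Fix $\ell_0$ so large that $\mu(1-\hat c_z)\le\varepsilon_0$ and
$$\sum_{Z\ni0\text{ connected},\ \#Z=n}(e\zeta)^n\le2^{-n}\qquad(n\ge1).\tag{7.3}$$

Call $z$ **$\ell$-blocked** if there are bad cells $z=z_1,\dots,z_\ell$ with $z_{i+1}\in\Delta_{z_i}$. This event depends only on $Q_{J\ell}(z)\setminus\{z\}$. Its $\mu_{q'}$-probability is at most $2^{-\ell}$.

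**Lemma 14.** *There are $r$, $C$ and $\gamma>0$ such that, for all $\ell$, all $z$ and all local $f$,*
$$\mu\big(1_{\{z\text{ not }\ell\text{-blocked}\}}\operatorname{Var}_zf\big)\le C\,D_{Q_{J\ell+r}(z)}(f),\qquad\gamma\operatorname{Var}f\le D(f).$$

*Proof. Step 1.* Suppose two configurations differ only in the cell $y$ and have $\hat c_y=1$. Following the bootstrap percolation from $\Delta_y$ until $y$ is empty takes both to the same configuration. So they are joined by a legal path of bounded length, with flips in a fixed cube $Q_r(y)$. Each transition is used by a bounded number of these paths, and the weights under $\mu$ along a path are comparable. Cauchy–Schwarz gives
$$\mu(\hat c_y\operatorname{Var}_yf)\le C\,D_{Q_r(y)}(f).\tag{7.4}$$

*Step 2.* Let $A$ be a finite set of cells, with the configuration outside $A$ fixed. For $y\in A$, let $a_y\in[0,1]$ depend only on $A\cap\Delta_y$ and satisfy $\mu_A(1-a_y)\le\varepsilon_0$. We claim that
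$$\operatorname{Var}_Af\le4\sum_{y\in A}\mu_A(a_y\operatorname{Var}_yf).\tag{7.5}$$

Order $A$ so that the last coordinate is nondecreasing, and let $B_y$ be the set of predecessors of $y$. With norms in $L^2(\mu_A)$, put
$$\nabla_yf=f-\mu_yf,\qquad w_y=\|\mu_{B_y}\nabla_yf\|^2,\qquad f_y=\mu_{B_y\setminus\Delta_y}\nabla_yf.$$
Consider the orthogonal Hoeffding decomposition $f=\sum_{S\subset A}f^S$. The number $w_y$ is the sum of $\|f^S\|^2$ over the sets with $\min S=y$. The function $f_y$ is the sum of $f^S$ over the sets with $y\in S$ and $S\cap B_y\subset\Delta_y$. Hence
$$\sum_yw_y=\operatorname{Var}_Af,\qquad\|f_y\|^2\le w_y+\sum_{y'\in A\cap\Delta_y}w_{y'}.$$
Now write
$$\mu_{B_y}\nabla_yf=\mu_{B_y}(a_y\nabla_yf)+\mu_{A\cap\Delta_y}\big((1-a_y)f_y\big).$$
Cauchy–Schwarz gives $w_y\le2\mu_A(a_y\operatorname{Var}_yf)+2\varepsilon_0\|f_y\|^2$. Summing over $y$ and using $2\varepsilon_0(\#\Delta_0+1)=\frac12$ proves (7.5).

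For the spectral gap, take $A$ containing the support of $f$ and $a_y=\mu(\hat c_y\mid\eta_A)$. Then combine (7.5) with (7.4).

*Step 3.* Let $Q=Q_{J\ell}(z)$. Build a random set $\mathcal A\subset Q$ layer by layer, from the bottom, by the rule
$$y\in\mathcal A\iff\mu_{\mathcal A\cap\Delta_y}(1-\hat c_y)(\eta)\le\varepsilon_0.$$
For each fixed $A$, the event $\{\mathcal A=A\}$ does not depend on $\eta_A$. On this event, (7.5) applies with $a_y=\hat c_y$.

If $y\in Q\setminus\mathcal A$, then $y$ is bad. Also $\Delta_y\not\subset\mathcal A$, because $\mu(1-\hat c_y)\le\varepsilon_0$. Iterating this observation shows that $z$ is $\ell$-blocked whenever $z\notin\mathcal A$. Therefore
$$\mu\big(1_{\{z\text{ not }\ell\text{-blocked}\}}\operatorname{Var}_zf\big)\le\sum_{A\ni z}\mu\big(1_{\{\mathcal A=A\}}\operatorname{Var}_Af\big)\le4\sum_{y\in Q}\mu(\hat c_y\operatorname{Var}_yf).$$
Now apply (7.4). ∎

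### 7.2 A criterion for convergence

Put
$$\delta(t)=\int\|\delta_\eta P_t-\mu\|_{Q_t}\,\mu_{q_0}(d\eta).$$
Given $t$, let $\ell=\lceil\log^2t\rceil$, and let $W$ be the number of $\ell$-blocked cells in $Q_t$.

**Lemma 15.** *There is $c_2>0$ such that, for large $t$ and $(\log t)^{2d+2}\le T\le t/4$,*
$$\delta(t)\le Ce^{-ct}+Ct^{d+1}\sup_{T\le s\le2T}\mathbb P_{\mu_{q_0}}\big(W(\eta(s))>c_2t\big).$$

*Proof.* Let $\Lambda=Q_{\lceil(v+2)t\rceil}$, at first with periodic boundary conditions. Cover this torus by a bounded number of translates of $Q_t$. Let $\mathcal B$ be the event that one of these translates contains more than $c_2t$ blocked cells.

The first inequality of Lemma 14 is local, so it holds on the torus. For a probability density $g$, subadditivity and (2.1) give
$$\operatorname{Ent}_\Lambda g\le C\sum_z\mu(\operatorname{Var}_z\sqrt g)\le C\ell^dD(\sqrt g)+\mu(gV)+C_2c_2t,\qquad V=Ct^d1_{\mathcal B}.$$
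Here we used $\operatorname{Var}_z\sqrt g\le\mu_z(g)$ on the event that $z$ is blocked. The constant $C_2$ does not depend on $c_2$. Choose $c_2=\gamma/(16C_2)$.

Apply Corollary 7 with $w=1/|\Lambda|$. The resulting time $T'$ satisfies $T'\le C(\log t)^{2d+1}\le T$. Since $\|F\|_\infty\le C\|F\|_{|\Lambda|}$, every configuration $\xi$ and every event $G$ satisfy
$$P^V_{T'}1_G(\xi)\le Ce^{\gamma t/16}\mu(G)^{1/4}.$$

Run the periodic process from $\eta$ until time $T+T'$, killing at rate $V$ during $[T,T+T']$. By (2.3), the surviving law is at most $e^{\gamma t/2}\mu$ after discarding mass at most $Ce^{-\gamma t/16}$. For the remaining time, which is at least $t/2$, use empty boundary conditions and apply (2.4). By finite speed, the process without killing agrees with the infinite-volume process in $Q_t$, except with probability $Ce^{-ct}$.

Hence $\|\delta_\eta P_t-\mu\|_{Q_t}$ is at most $Ce^{-ct}$ plus the killed mass. Averaged over $\eta$, the killed mass is at most
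$$Ct^{d+1}\sup_{T\le s\le2T}\mathbb P^{\rm per}_{\mu_{q_0}}(\eta(s)\in\mathcal B).$$
Translation invariance on the torus and finite speed bound the last probability by $C\,\mathbb P_{\mu_{q_0}}(W(\eta(s))>c_2t)+Ce^{-ct}$. ∎

### 7.3 Proof of Theorem 1(b)

We claim that, at every time $s$, the vacancies of $\eta(s)$ stochastically dominate those of $\mu_{q'}$. By finite speed, it suffices to prove this in finite boxes with empty boundary conditions.

List the sites so that the last coordinate is nondecreasing. Condition on all clocks, and on the initial values and coins of the sites listed before $x$. By orientation, this determines the trajectories of those sites and which rings at $x$ are legal. So $\eta_x(s)$ is either $\eta_x(0)$ or one specified coin at $x$. In both cases it equals $0$ with conditional probability at least $q'$. This proves the claim.

Since $W$ increases when sites are filled, it remains to bound $\mu_{q'}(W>m)$. Every blocked cell lies in a connected component of bad cells of size at least $\ell$. These components are almost surely finite, by (7.2) and (7.3). So $W>m$ implies that there are disjoint connected sets of bad cells, each meeting $Q_t$ and of size at least $\ell$, whose total size exceeds $m$. Index each set by its first cell in $Q_t$. By (7.2) and (7.3), for large $t$,
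$$\mu_{q'}(W>m)\le e^{-m}\Big(1+\sum_{n\ge\ell}2^{-n}\Big)^{\#Q_t}\le2e^{-m}.$$
Lemma 15 now gives $\delta(t)\le Ce^{-ct}$. ∎

### 7.4 Proof of Theorem 4

Here $q'=q$, so no constant depends on $q_0$. Put
$$\bar\delta(s)=\|\mu_{q_0}P_s-\mu\|_{Q_s}\le\delta(s).$$
For large $t$ and $(\log t)^{2d+2}\le T\le\sqrt t$, we claim that
$$\sup_{T\le s\le2T}\bar\delta(s)\le t^{-3d}\quad\Longrightarrow\quad\delta(t)\le Ct^{d+1}e^{-ct/T^d}.\tag{7.6}$$

Fix $s\in[T,2T]$. Since $J\ell\le T$, a given cell $z$ is blocked at time $s$ with probability at most $t^{-3d}+2^{-\ell}$. By finite speed, this event is contained in an event of probability at most $2t^{-3d}$ that depends only on the initial values, clocks and coins in $Q_{3vT}(z)$.

If $W>c_2t$, there are $k=\lceil ct/T^d\rceil$ blocked cells in $Q_t$ for which these cubes are disjoint. By independence, this has probability at most
$$(2t^{-3d}\,\#Q_t)^k\le e^{-k}.$$
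Lemma 15 now gives (7.6).

First take $T=t^{1/(2d)}$. Choose $t_0$ so that, for all $t\ge t_0$, the implication (7.6) applies, $2T\le t-1$, and
$$Ct^{d+1}e^{-c\sqrt t}\le e^{-t^{1/3}}\le t^{-6d^2}.$$
By finite speed and stationarity of $\mu$, we have $\sup_{s\le t_0}\bar\delta(s)\to0$ as $q_0\to q$. So, for $q_0$ close enough to $q$,
$$\bar\delta(s)\le s^{-6d^2}\qquad(1\le s\le t_0).$$
Since $T^{-6d^2}=t^{-3d}$, the implication (7.6) extends this bound to all $s\ge1$, by induction over unit time intervals. It also gives $\delta(t)\le e^{-t^{1/3}}$ for all $t\ge t_0$.

Finally take $T=(\log t)^{2d+2}$. For large $t$ we have $e^{-T^{1/3}}\le t^{-3d}$, so the hypothesis of (7.6) holds. Its conclusion gives
$$\delta(t)\le C\exp\big(-ct/(\log t)^{2d(d+1)}\big).\qquad∎$$
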